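\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\def\pr#1{{\bf P}^{#1}}
\def\eps{\varepsilon}

\begin{document}

\title{Uniform Behavior of Seshadri Constants on Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that on every smooth complex projective surface, and for every big and nef class $L$, the Seshadri constant at $n\ge450$ very general points equals $\sqrt{L^2/n}$ up to a relative error smaller than $2^{-2^{n/9-50}}$, unless the surface is fibered by curves of degree less than $3\sqrt{L^2/n}$. Neither the error nor the threshold depends on the surface or on $L$. As applications we bound the multiplicities of abnormal curves from below and give a criterion for ampleness on blow ups. We also extend Nagata's inequality on $\pr2$ to very general infinitely near points with arbitrary proximities.
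\end{abstract}

\section{Introduction}

Suppose a surface $X$ with an ample class $L$ is blown up at $n$ very general points, with exceptional classes $E_i$. If $n$ is not too small, one expects $L-t(E_1+\cdots+E_n)$ to be nef whenever its self-intersection is non-negative, unless $X$ is covered by curves of small degree. OpenAI has recently proved this for $\pr2$, where it is Nagata's conjecture \cite{refN,refOa}, and for every pair $(X,L)$ once $n$ passes a threshold depending on the pair \cite{refOb}.

The known thresholds are at least as large as $L^2$, so for a given $n$ they leave out every polarization of large degree. This is the case one meets when points of unequal multiplicities are blown up in stages, since the surface and the polarization change at each stage. Here we fix $n$ and let $X$ and $L$ be arbitrary. We show that the expectation can fail only by an amount which is doubly exponentially small in $n$ (Theorem \ref{main}). In this generality the best estimate we know of in the literature has an error of order $1/n$.

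\subsection{Seshadri constants}

Let $X$ be a smooth projective surface over ${\bf C}$ and let $L$ be a big and nef ${\bf R}$-divisor class. For a nonzero vector $\ell=(l_1,\dots,l_n)$ of non-negative reals, put
$$\eps(X,L,n,\ell)=\inf_C\frac{L\cdot C}{\sum_i l_i\,{\rm mult}_{p_i}C},$$
where $p_1,\dots,p_n$ are very general points and $C$ runs over the irreducible curves for which the denominator is positive. This is the largest $t$ for which $L-t\sum l_iE_i$ is nef, so it is at most $\sqrt{L^2/\ell^2}$, where $\ell^2=\sum l_i^2$. We omit $\ell$ from the notation when all $l_i=1$. Following \cite{refN} and \cite{refHR}, a curve giving a ratio smaller than $\sqrt{L^2/\ell^2}$ is called {\it abnormal}. By a {\it fibration of $L$-degree $e$} we mean a morphism of $X$ onto a smooth curve, with connected fibers $F$ such that $L\cdot F=e$.

There are two classical ways to bound $\eps$ from below. The first, due to Xu \cite{refX} and Ein--Lazarsfeld \cite{refEL}, is to differentiate an abnormal curve as one of the points moves. Harbourne and Ro\'e \cite{refHR} combine it with the index theorem to show that the possible values of $\eps$ are discrete away from $\sqrt{L^2/\ell^2}$. The second, used by Biran \cite{refBi} and Ro\'e \cite{refR}, is to let several points collide and to glue nef classes on the components of a degenerate surface.

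We use the second method to strengthen the first. Differentiation works best at a point whose weight $l_i$ is small. The homogeneous problem has no such point, but a collision can create one. Nine points of weight $1$ can be traded for one point of weight $3$. By the recent work on Nagata's conjecture, they can equally be traded for a point of weight slightly less than $3$ followed by $R$ infinitely near points of weight about $3/R$. Passing from the first option to the second has two effects. A curve which misses the new points loses an amount of order $1/R$, and so is no longer abnormal if the previous error was smaller than that. A curve which passes through them can be differentiated there, and so causes an error of order at most $1/R^2$. Thus every group of nine points squares the error. This is Lemma \ref{square}, the main new step.

\subsection{Applications}

Throughout the paper we write
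$$g(n)=2^{2^{n/9-50}}.$$

\begin{thm}\label{main}
Let $X$ be a smooth projective surface, $L$ a big and nef ${\bf R}$-divisor class, and $n\ge450$. If $X$ has no fibration of $L$-degree less than $3\sqrt{L^2/n}$, then
$$\eps(X,L,n)>\sqrt{\frac{L^2}{n}}\,\sqrt{1-\frac{1}{n\,g(n)}}.$$
\end{thm}

Theorem \ref{weighted} is a version with weights. When $L$ is rational, \cite[Lemma 2.1.3]{refHR} shows that the bound holds on a nonempty Zariski-open set of configurations, and not only at very general ones.

One consequence is that a homogeneous abnormal curve which is not explained by a fibration must have enormous multiplicity.

\begin{cor}\label{mult}
Let $C$ be an irreducible curve on a smooth projective surface $X$, with multiplicity $m\ge1$ at each of $n\ge450$ very general points. If $C^2<nm^2$, then either $m^2>g(n)$ or $X$ has a fibration of $C$-degree less than $3m$.
\end{cor}

Another is a counterpart, for all surfaces, of the ampleness criterion which \cite[Corollary 1.2.4]{refHR} gives for $\pr2$ and $m$ up to about $\sqrt{n/2}$.

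\begin{cor}\label{ample}
Let $L$ be an ample divisor on $X$, and let $n\ge450$ and $m\ge1$ be integers with $m^2\le g(n)$. Assume that $X$ has no fibration of $L$-degree at most $3m$. Then $L-m(E_1+\cdots+E_n)$ is ample on the blow up of $n$ general points if and only if $L^2>nm^2$.
\end{cor}

Differentiation at an infinitely near point also gives an exact result in the plane. Nagata's inequality is now known for distinct points \cite{refOa} and for consecutive points on a very general smooth branch \cite{refTe}. It holds in fact for every type of cluster. (The terminology is recalled in Subsection \ref{abn}.)

\begin{thm}\label{clusters}
Let $K$ be a cluster of $n\ge10$ proper or infinitely near points of $\pr2$, very general among clusters with the same proximities. Every plane curve $C$ satisfies
$$\sum_{p\in K}{\rm mult}_pC\le\sqrt n\,\deg C.$$
\end{thm}

To compare Theorem \ref{main} with earlier work, write lower bounds as $\sqrt{L^2/n}\sqrt{1-1/f(n)}$, as in \cite{refHR}. Syzdek and Szemberg \cite{refSS} obtain $f(n)=n$ on every surface without a fibration. When the Picard group is generated by $L$, Harbourne and Ro\'e obtain an $f(n)$ of order about $n\log\log n$, for $n$ large depending on $X$. On $\pr2$ they obtain a quadratic $f(n)$. The theorem of \cite{refOb} allows $f(n)=\infty$ for $n\ge n_0(X,L)$, and Bruce \cite{refBr} and Ito \cite{refI} show that $n_0=4k^2L^2$ suffices if $kL$ is very ample and $X\ne\pr2$. Those results are stronger than Theorem \ref{main} where they apply, and in particular Theorem \ref{main} says nothing new about $\pr2$. What it adds is $f(n)=n\,g(n)$ for all $X$ and $L$ at once, with no condition on $L^2$, on the canonical class or on the Picard number.

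The hypothesis on fibrations cannot be weakened by replacing $3$ with $1$. A smooth rational normal scroll of degree $n-1$ in $\pr n$ has no curve of degree less than $1>\sqrt{L^2/n}$, yet its hyperplane section through $n$ points shows that $f(n)\le n$.

One would like to know that $\eps(X,L,n)=\sqrt{L^2/n}$ exactly under the hypotheses of Theorem \ref{main}. We do not prove this: each squaring of the error uses up nine points, so the process stops after finitely many steps. Nor do our results determine the nef cone of a very general blow up of $\pr2$.

\section{Main Results}

The first subsection studies curves which are abnormal for a weighted cluster. The second returns to distinct points and proves the results stated in the introduction.

\subsection{Abnormal Curves}\label{abn}

A {\it cluster} $K$ is a finite set of proper or infinitely near points of $X$ which contains, with each point, all the points that must be blown up to reach it. A point $q$ is {\it proximate} to $p$ if it lies on the exceptional curve of $p$ or on a strict transform of that curve. It is a {\it satellite} if it is proximate to two points, and {\it free} otherwise; proper points are free. For a curve $C\subset X$ we write $h_p$ for the multiplicity at $p$ of its strict transform. Then $h_p$ is at least the sum of the $h_q$ over the points $q$ proximate to $p$.

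Ordered clusters with given proximities are parameterized by a smooth irreducible variety. Fix a countable algebraically closed field $k_0\subset{\bf C}$ over which $X$ is defined. We call $K$ {\it very general} if it lies on no proper closed subset of this variety defined over $k_0$. Every subcluster of $K$ is then very general too.

We say that $q\in K$ is a {\it last free point} of $C$ if $q$ is free, $h_q>0$, and $C$ passes through no other free point of $K$ infinitely near to $q$. Every curve meeting $K$ has one. The following lemma is the inequality of \cite{refX} and \cite{refEL}, adapted to clusters. A similar differentiation is used for quasimonomial valuations in \cite{refDHKRS}.

\begin{lem}\label{xu}
Let $K$ be very general, let $C$ be an irreducible curve, and let $q\in K$ be a last free point of $C$. Then
$$C^2\ge\sum_{p\in K}h_p^2-h_q.$$
\end{lem}

\begin{proof}
Discard the points with $h_p=0$, so that all points following $q$ are satellites. Let $S$ be the blow up of $X$ at the points of $K$ other than $q$ and those following it. Choose local coordinates $(z,y)$ on $S$ at $q$. If $q$ is infinitely near, take $y=0$ to be the exceptional curve through $q$. If $q$ is proper, take $y=0$ not tangent to $C$.

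Let $B$ be the closure over $k_0$ of the point $(K,C)$ in the product of the variety of clusters with the Hilbert scheme of $X$. Then $(K,C)$ is a very general point of $B$, and $B$ dominates the variety of clusters. The projection is therefore a submersion at $(K,C)$, and the multiplicities and the local intersection numbers with exceptional curves are constant nearby. So we may move $q$ to $(t,0)$, with the satellites following it and the other points fixed, and obtain a holomorphic family of curves $C_t\subset S$ with the same multiplicities. Here $C_0$ is the strict transform of $C$.

Differentiating local equations of $C_t$ at $t=0$ gives a section $\sigma$ of ${\cal O}_S(C_0)|_{C_0}$. Let $\phi(z,y,t)$ be a local equation near $q$. The function $\phi(z,0,t)$ vanishes at $z=t$ to a constant order $c\ge1$. Hence $\partial_t\phi(z,0,0)$ has order exactly $c-1$. Thus $\phi$ does not divide $\partial_t\phi$ at $t=0$, and $\sigma\ne0$.

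Put $\psi(z,y,t)=\phi(z+t,y,t)$, so that $\partial_t\phi=\partial_t\psi-\partial_z\psi$ at $t=0$. Since only satellites follow $q$, the valuation $v$ of each exceptional curve over $q$ is monomial in $z$ and $y$. Also $v(\psi)$ is independent of $t$. Therefore $v(\partial_t\psi)\ge v(\psi)$ and $v(\partial_z\psi)\ge v(\psi)-v(z)$.

Let $E_p$ denote total transforms of exceptional curves on the blow up of $K$, and let $\tilde C$ be the strict transform of $C$ there. The exceptional part over $q$ of the divisor of $z$ is $E_q$, because the strict transform of $z=0$ contains no satellite following $q$. So $\sigma$ gives a nonzero section of ${\cal O}(\tilde C+E_q)|_{\tilde C}$. Taking degrees, $\tilde C^2+h_q\ge0$.
\end{proof}

Now give the points of a very general cluster $K$ real weights $w=(w_p)$, and put $Q=\sum w_p^2$. Until the end of this subsection we assume:
\begin{itemize}
\item[(H1)] $0<w_p\le3$ for all $p$;
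\item[(H2)] $K$ contains $400$ proper points of weight $1$ with no point of $K$ infinitely near to them;
\item[(H3)] $L$ is nef, $L^2=Q$, and $X$ has no fibration of $L$-degree less than $3$.
\end{itemize}
An irreducible curve $C$ with multiplicity vector $h=(h_p)$ is {\it abnormal} for $(K,w)$ if $L\cdot C<w\cdot h$. For such a curve put
$$\lambda=\frac{w\cdot h}{Q},\qquad V=\sum_p(h_p-\lambda w_p)^2,\qquad \delta(C)=Q\left(1-\frac{(L\cdot C)^2}{(w\cdot h)^2}\right).$$
We call the positive number $\delta(C)$ the {\it defect} of $C$. We have $V=\sum h_p^2-Q\lambda^2$, and the index theorem gives $C^2\le(L\cdot C)^2/Q=(Q-\delta(C))\lambda^2$. By Lemma \ref{xu},
\begin{equation}\label{basic}
V+\delta(C)\lambda^2\le h_q\qquad\hbox{for every last free point $q$ of $C$}.
\end{equation}
For distinct points this is a form of \cite[Lemma 2.1.4(b)]{refHR}.

\begin{lem}\label{first}
Every abnormal curve $C$ satisfies:
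\begin{itemize}
\item[(a)] $\lambda\ge0.9$;
\item[(b)] $\delta(C)\le3/2$;
\item[(c)] $h_p\ge1.8\,\lambda$ at each point $p$ of weight $3$.
\end{itemize}
\end{lem}

\begin{proof}
Let $q$ be a last free point of $C$ and put $a=h_q$. By (\ref{basic}), $(a-\lambda w_q)^2\le V<a$.

(a) Suppose $\lambda<0.9$. Then $\lambda w_q<2.7$, which forces $a\le4$ and so $V<4$. The points in (H2) contribute at least $400\,{\rm dist}(\lambda,{\bf Z})^2$ to $V$, so $\lambda<0.1$. Now $\lambda w_q<0.3$, which forces $a=1$. Hence $V<1$ and $\lambda<0.05$. Each point of $K$ on $C$ then contributes more than $(0.85)^2>1/2$ to $V$. So $q$ is the only such point, and it is proper.

Lemma \ref{xu} gives $C^2\ge0$, while $C^2\le Q\lambda^2=w_q^2/Q<1$. Thus $C^2=0$. Since $C$ passes through a very general point, it moves in a family of pairwise disjoint curves, and so is a general fiber of a fibration. Its degree is $L\cdot C<w_q\le3$, contrary to (H3).

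(b) and (c). Suppose $C$ misses all the points in (H2). Then
$$a>V\ge400\lambda^2+(a-\lambda w_q)^2\ge\frac{400}{409}\,a^2.$$
This gives $a=1$ and $400\lambda^2<1$, contrary to (a). So we may take $q$ to be one of the points in (H2). Then (\ref{basic}) and (a) give
$$\delta(C)\lambda^2+\sum_{p\ne q}(h_p-\lambda w_p)^2\le a-(a-\lambda)^2\le\lambda+\frac14\le1.44\,\lambda^2.$$
Hence $\delta(C)\le1.44$, and $|h_p-3\lambda|\le1.2\,\lambda$ when $w_p=3$.
\end{proof}

For an integer $R\ge2$, a {\it block of order $R$} is a weighted cluster $x,q_1,\dots,q_R$ of the following kind. The point $x$ is proper, and $q_1$ lies on its exceptional curve $E$. For $i\ge2$, the point $q_i$ is the satellite where the exceptional curve of $q_{i-1}$ meets the strict transform of $E$. The weights are
$$w_x=R\eta,\qquad w_{q_1}=\cdots=w_{q_R}=\eta,\qquad\hbox{where }\eta=\frac{3}{\sqrt{R(R+1)}}.$$
Their squares add up to $9$. So replacing a proper point of weight $3$, with no point of $K$ infinitely near to it, by a block based at that point preserves $Q$ and (H1)--(H3).

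\begin{lem}\label{square}
Suppose that every abnormal curve for $(K,w)$ has defect at most $\delta$, where $0<\delta\le3/2$. Let $x_1,\dots,x_k$ be proper points of weight $3$ with no point of $K$ infinitely near to them, and let $R\ge2$ be an integer with $R+1\le5k/\delta$. Let $(K',w')$ be a very general cluster obtained by replacing each $x_i$ by a block of order $R$ based at $x_i$. Then every abnormal curve for $(K',w')$ has defect at most
$$\frac{27}{R(R+1)}.$$
\end{lem}

\begin{proof}
Let $C$ be abnormal for $(K',w')$. We first show that $C$ passes through a point of $K'$ not in $K$. If it does not, then
$$w'\cdot h=w\cdot h-3\Big(1-\sqrt{\tfrac{R}{R+1}}\,\Big)\sum_ih_{x_i}\le w\cdot h-\frac{3}{2(R+1)}\sum_ih_{x_i}.$$
In particular $C$ is abnormal for $(K,w)$, so $h_{x_i}\ge1.8\,(w\cdot h)/Q$ by Lemma \ref{first}(c). Since $\delta/Q<1/4$, we get
$$\frac{w'\cdot h}{w\cdot h}\le1-\frac{2.7\,k}{(R+1)Q}\le1-0.54\,\frac\delta Q\le\sqrt{1-\frac\delta Q}\le\frac{L\cdot C}{w\cdot h}.$$
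This contradicts $L\cdot C<w'\cdot h$.

So $C$ passes through the point $q_1$ of one of the new blocks, with some multiplicity $a\ge1$. This is a last free point of $C$. From now on $\lambda$ and $\delta(C)$ refer to $(K',w')$. Put $u=\lambda\eta$. Keeping in $V$ only the terms from $q_1,\dots,q_R$, we obtain from (\ref{basic})
$$\delta(C)\lambda^2\le a-(a-u)^2-(R-1)\,{\rm dist}(u,{\bf Z})^2.$$

If $u<1/2$, the right side is at most $1-(1-u)^2-(R-1)u^2=u(2-Ru)$. But Lemma \ref{first}(a), applied to $(K',w')$, gives
$$Ru=3\lambda\sqrt{R/(R+1)}\ge2.7\sqrt{2/3}>2.$$
This contradicts $\delta(C)>0$. Hence $u\ge1/2$, and
$$\delta(C)\lambda^2\le a-(a-u)^2\le u+\frac14\le3u^2=3\eta^2\lambda^2,$$
as claimed.
\end{proof}

\begin{cor}\label{iterate}
Let $j\ge0$. Suppose $K$ consists of proper points, at least $j+4$ of which have weight $3$. Then $j+4$ of them can be replaced by blocks, of orders depending only on $j$, so that every abnormal curve has defect at most $1/(2\cdot2^{2^j})$.
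\end{cor}

\begin{proof}
By Lemma \ref{first}(b) we may apply Lemma \ref{square} with $\delta=3/2$, $k=4$ and $R=12$. All defects are then at most $27/156<1/4$.

Suppose all defects are at most $1/(2M)$ for an integer $M\ge2$. Apply Lemma \ref{square} to one more point, with $k=1$ and $R=10M-1$. All defects are then at most $27/(90M^2)<1/(2M^2)$. Starting from $M=2$ and doing this $j$ times gives the result.
\end{proof}

\subsection{Applications}

To pass from blocks to distinct points we need one result from the recent work on Nagata's conjecture. Let $\Delta(A,B)$ be the triangle with vertices $(0,0)$, $(A,0)$ and $(0,B)$. When $A/B$ is rational, it defines a toric surface with an ample ${\bf R}$-divisor. Write $\eps(\Delta(A,B);r)$ for the Seshadri constant of that divisor at $r$ very general points. In his account of OpenAI's argument, Ito proves \cite[Proposition 8.1]{refI} that
$$\eps(\Delta(A,B);r)\ge\eps(\Delta(c,AB/c);r)\qquad\hbox{if }c>0,\ A\ge2c,\ B\ge3c.$$
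Also $\eps(\Delta(1,r);r)=1$, because two general hyperplane sections of the cone over a rational normal curve of degree $r$ meet in $r$ smooth points. Taking $c=1$ and $r=9$, we get for all $R\ge1$
\begin{equation}\label{nine}
\eps\Big(\Delta\Big(3\sqrt{\tfrac R{R+1}},\,3\sqrt{\tfrac{R+1}R}\,\Big);9\Big)\ge1.
\end{equation}

The next lemma is the gluing argument of \cite{refBi} and \cite{refR}, carried out with a weighted blow up.

\begin{lem}\label{glue}
Let $(K,w)$ be a disjoint union of proper points and $J$ blocks. Let $\ell=(l_1,\dots,l_n)$ consist of the weights of the points outside the blocks, together with $9J$ entries equal to $1$. If $t>0$ and $L\cdot C\ge t\,(w\cdot h)$ for every irreducible curve $C\subset X$, then $\eps(X,L,n,\ell)\ge t$.
\end{lem}

\begin{proof}
For a block $x,q_1,\dots,q_R$, choose coordinates $(z,y)$ at $x$ such that $q_1$ is the tangent direction of $y=0$. The monomial valuation with $v(z)=R$ and $v(y)=R+1$ satisfies
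$$v(C)=Rh_x+h_{q_1}+\cdots+h_{q_R}.$$
So the block contributes $\eta\,v(C)$ to $w\cdot h$.

Let $T$ be a small disc with coordinate $s$. For each block, blow up $X\times T$ at $(x,0)$ with weights $(R,R+1,1)$ on $(z,y,s)$. The exceptional divisor $P$ is the weighted plane ${\bf P}(R,R+1,1)$, and $-P|_P={\cal O}(1)$. Choose nine very general points $(\alpha:\beta:1)$ of $P$, and through each take the section $s\mapsto(\alpha s^R,\beta s^{R+1},s)$. At each point of $K$ outside the blocks take the constant section. Blow up these $n$ disjoint sections, with exceptional divisors ${\cal E}_i$, and consider the ${\bf R}$-Cartier class
$${\cal F}=L-t\sum_{\rm blocks}3\sqrt{R(R+1)}\,P-t\sum_il_i{\cal E}_i.$$

We claim that ${\cal F}$ is nef on the central fiber. On the strict transform of $X\times\{0\}$ it is positive on the exceptional curves. If $\tilde C$ is the strict transform of a curve $C\subset X$, then $P\cdot\tilde C=v(C)/(R(R+1))$, and so
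$${\cal F}\cdot\tilde C=L\cdot C-t\,(w\cdot h)\ge0.$$
On the blow up of $P$, the class ${\cal F}/t$ is $3\sqrt{R(R+1)}\,{\cal O}(1)$ minus the nine exceptional curves. The triangle of ${\cal O}(1)$ has legs $1/R$ and $1/(R+1)$, so this class is nef by (\ref{nine}). The claim follows.

Let ${\cal A}$ be relatively ample over $T$. For each $\epsilon>0$, the class ${\cal F}+\epsilon{\cal A}$ is ample on the central fiber, hence on nearby fibers. These are blow ups of $X$ at $n$ distinct points, so the same class is ample on the blow up at very general points. Letting $\epsilon\to0$ shows that $L-t\sum l_iE_i$ is nef there.
\end{proof}

\begin{thm}\label{weighted}
Let $L$ be a big and nef ${\bf R}$-divisor class on $X$. Let $\ell=(l_1,\dots,l_n)$ have entries in $(0,3]$, at least $N\ge450$ of which equal $1$. If $X$ has no fibration of $L$-degree less than $3\sqrt{L^2/\ell^2}$, then
$$\eps(X,L,n,\ell)\ge\sqrt{\frac{L^2}{\ell^2}}\,\sqrt{1-\frac1{2\,\ell^2g(N)}}.$$
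\end{thm}

\begin{proof}
Rescale $L$ so that $L^2=\ell^2$. Put $j=\lfloor(N-436)/9\rfloor$, so that $2^{2^j}\ge g(N)$. Replace $9(j+4)$ entries of $\ell$ equal to $1$ by $j+4$ entries equal to $3$, and assign the resulting weights to very general points of $X$. At least $400$ weights are still equal to $1$, so (H1)--(H3) hold with $Q=\ell^2$.

By Corollary \ref{iterate}, we can replace these $j+4$ points of weight $3$ by blocks so that
$$L\cdot C\ge\sqrt{1-\frac1{2\,\ell^2g(N)}}\;(w\cdot h)$$
for every abnormal curve $C$. The inequality is automatic for the other irreducible curves. Now apply Lemma \ref{glue}.
\end{proof}

It remains to deduce the statements of the introduction.

\begin{proof}[Proof of Theorem \ref{main}]
Take $\ell=(1,\dots,1)$ and $N=n$ in Theorem \ref{weighted}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{mult}]
By Lemma \ref{xu}, $C^2\ge nm^2-m>0$, so $L=C$ is big and nef. Since $L^2\le nm^2-1$, testing on $C$ gives
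$$\eps(X,L,n)^2\le\frac{(L^2)^2}{n^2m^2}\le\frac{L^2}{n}\Big(1-\frac1{nm^2}\Big).$$
We have $3\sqrt{L^2/n}<3m$. So if $X$ has no fibration of $C$-degree less than $3m$, Theorem \ref{main} applies and gives $m^2>g(n)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ample}]
The condition is clearly necessary. Suppose $L^2\ge nm^2+1$. Let $\ell$ consist of $n$ entries equal to $1$, followed if necessary by entries in $(0,1]$, chosen so that $m^2\ell^2=L^2-1$. Then $L^2/\ell^2=m^2+1/\ell^2$, so $3\sqrt{L^2/\ell^2}<3m+1$. Degrees of fibrations are integers, so Theorem \ref{weighted} applies with $N=n$.

The square of the resulting bound is
$$m^2+\frac1{\ell^2}\Big(1-\frac{m^2+1/\ell^2}{2g(n)}\Big)>m^2.$$
Forgetting the extra points, $L-t(E_1+\cdots+E_n)$ is nef at very general points for some $t>m$. It is ample for small $t>0$, hence for $t=m$. Ampleness is an open condition, so the same holds at general points.
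\end{proof}

\begin{proof}[Proof of Theorem \ref{clusters}]
Let $H$ be the class of a line. By \cite[\S5]{refTe}, for very general local coordinates $(z,y)$ on $\pr2$, the monomial valuation with $v(z)=1$ and $v(y)=n>9$ satisfies $v(C)\le\sqrt n\deg C$ for all curves $C$. Equivalently, $\sqrt nH-\sum E_i$ is nef on the blow up of the first $n$ points of the branch $y=0$.

Now let $n=n_1+\cdots+n_r$, and choose distinct constants $c_i$. In $\pr2\times T$, successively blow up the sections $z=c_is$ of the surface $y=0$ and of its strict transforms, the $i$-th one $n_i$ times. The central fiber is the blow up just considered. The other fibers are blow ups of $r$ disjoint chains of free points, of lengths $n_i$. Nefness passes from a special fiber to a very general one, so the theorem holds for disjoint unions of chains of free points.

For arbitrary $K$, suppose an irreducible curve $C$ of degree $d$ has $\sum h_p>d\sqrt n$. Put $\lambda=\sum h_p/n$ and $V=\sum(h_p-\lambda)^2$. Then $d^2<n\lambda^2$, and Lemma \ref{xu} gives
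\begin{equation}\label{var}
V<\sum h_p^2-d^2\le h_q\qquad\hbox{for every last free point $q$ of $C$}.
\end{equation}
Let $K_C$ be the subcluster where $h_p>0$. It is not a disjoint union of chains of free points, for otherwise we could add very general proper points to reach $n$ points and contradict the case already proved. So some point $p$ has at least two points of $K_C$ proximate to it. Choose $p$ with no predecessor having this property.

The points of $K_C$ in the first neighborhood of $p$ are then free. Let $p'$ be one of them, and let $p''\in K_C$ be another point proximate to $p$. Put $a=h_{p'}$ and $b=h_{p''}$, so that $h_p\ge a+b$. Some last free point equals $p'$ or follows it, and has multiplicity at most $a$. Using only $p$, $p'$ and $p''$ to estimate $V$, we get from (\ref{var})
$$a>V\ge\frac{(h_p-a)^2+(h_p-b)^2+(a-b)^2}{3}\ge\frac{b^2+a^2+(a-b)^2}3\ge\frac{a^2}2.$$
Thus $a=1$ and $V<1$, which forces $h_p=2$ and $b=1$.

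The number $nV$ is the sum of the squared differences of all pairs of multiplicities. Unless all but one of the multiplicities are equal, this sum is at least $2(n-2)>n$. So every point of $K$ other than $p$ has multiplicity $1$. Now (\ref{var}) reads $0<n+3-d^2\le1$, that is, $d^2=n+2$.

By the proximity inequalities, $p$ is proper and $K$ has at most one satellite. Hence $K$ has at least $n-2$ free points of multiplicity $1$. Impose the multiplicities of $C$ on curves of degree $d$ one point at a time, starting with $p$, which imposes three conditions. Each free simple point then imposes one more. Indeed, it is very general in the plane or on an exceptional curve, and that curve is not in the base locus because it is not contained in the strict transform of $C$. Therefore
$$\frac{d(d+3)}2-3\ge n-2=d^2-4.$$
This gives $d\le3$ and $n\le7$, a contradiction.
\end{proof}

\end{document}
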